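\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\ini}{x_{\mathit{in}}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Val}{\mathsf{Val}}
\DeclareMathOperator{\Loop}{\mathsf{Loop}}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}

\title{Polynomial Invariants of Branching Vector Addition Systems\\
with multilinear updates and nested resets}
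\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm computing the Zariski closure of the set of vectors
that can be built with finitely many rational multilinear maps. No
invertibility is assumed. The expressions may moreover be constrained by
any number of counters, which are incremented, decremented, reset in a
nested way, and shared or copied among subexpressions. It follows that all
polynomial invariants of a recursive affine program with local variables,
parameters and return values can be computed, even in the presence of such
counters. The proof rests on two notions. A \emph{productive context} can
be iterated to make counters large, without changing the computed value
in the limit. Its \emph{filtered closure} is an algebraic group, which
serves as a macro-step. We show that trees of bounded height over finitely
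many macro-steps describe the whole closure.
\end{abstract}

\section{Introduction}

\paragraph{Context: computing polynomial invariants.}
An affine program has rational variables, affine assignments and
nondeterministic branching. Its strongest polynomial invariant at a
location is the ideal of all polynomials that vanish there, or
equivalently the Zariski closure of the set of reachable vectors.
Karr~\cite{Karr} computed the relations of degree one. M\"uller-Olm and
Seidl~\cite{MS} computed the relations of any given degree, for programs
with recursive procedures and with both global and local variables.
Removing the degree bound is much harder. Hrushovski, Ouaknine, Pouly and
Worrell~\cite{HOPW} did so for programs without procedures, by computing
the closure of a finitely generated matrix semigroup. Their algorithm
builds on the one of Derksen, Jeandel and Koiran for groups~\cite{DJK}.

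For recursive programs, the problem is stated as open by Ait El Manssour,
Naraghi, Shirmohammadi and Worrell~\cite{ANSW}, who trace it back
to~\cite{MPS}. Their work is the closest to ours. Given a morphism
$\varphi$ from words to rational matrices, they compute the closure of
$\varphi(L)$ when $L$ is a one-counter language, and they prove that this
is impossible for indexed languages. They ask about context-free
languages, and about Vector Addition Systems with States (VASS) having
more than one counter.

\paragraph{Local variables and multilinear maps.}
Languages of matrices model programs whose variables are all global,
since an execution is then a product of fixed matrices. Local variables
lead to other operations. Consider the procedure
\[
F(z):\qquad \textbf{return } z \qquad\textbf{or}\qquad
z_1:=F(z);\ \ z_2:=F(z+1);\ \ \textbf{return } z_1+z_2 .
\]
The affine maps computed by the two recursive calls are added, whereas
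they would be composed if the second call were $F(z_1)$. In general, the
effect of an execution is an affine function of the effect of each of its
calls separately. After homogenization, one has to compute the closure of
a set of vectors generated by \emph{multilinear maps}. These are the
vectors computed by a weighted tree automaton.

\paragraph{Our contribution.}
We solve this problem for arbitrary rational multilinear maps, and we do
so in the presence of counters (Theorem~\ref{thm:main}). The counters
travel from the root of an expression to its leaves and must remain
nonnegative. At a branching node, each of them is shared among the
children or copied to all of them, as in alternating branching
VASS~\cite{LS}. A node may also reset the first $j$ counters, for any $j$.
Acceptance is by coverability: the leaves impose no upper bound on the
counters. Exact final counter values are not treated in this paper.

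As a consequence, the strongest polynomial invariants of recursive affine
programs with local variables are computable
(Theorem~\ref{thm:programs}). The theorem also applies to sets generated
by several products, such as the matrix product together with the
entrywise product, and to nonassociative algebras. Context-free languages
and coverability languages of VASS with nested resets appear as special
cases.

The method has parallels in the analysis of Vector Addition Systems with one
zero-test by Bonnet, Finkel, Leroux and Zeitoun~\cite{BFLZ}. They show,
with a well ordering, that every limit of reachable states has a finite
pumpable witness, called a productive sequence. They pair the enumeration
of these witnesses with a separate test. They then build a Karp-Miller
tree whose steps are whole \emph{filtered} covers, and which is
accelerated only where the tested counter is zero. We carry the pairing of
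an enumeration with a test from
limits in $(\N\cup\{\omega\})^d$ over to limits in the Zariski topology,
and treat resets much as they treat the zero-test.
From~\cite{HOPW,ANSW} we take the use of matrices that have the same rank
as their square, and of the groups they generate.

\paragraph{The difficulty.}
The acceleration of Karp and Miller~\cite{KM}, extended to branching
systems in~\cite{VG}, is unsound for values. Take one counter, initially
$0$, the constant $(0,1)\in\Q^2$, and two unary symbols. The first one
increments the counter and applies a matrix $P$. The second one decrements
the counter and doubles the vector. Compare
\[
P=\begin{pmatrix}0&0\\0&1\end{pmatrix}
\qquad\text{and}\qquad
P=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
In the first system the closure is a line, and setting the counter to
$\omega$ after an increment is harmless. In the second one $P^2=0$, and
the only values are $(0,1)$, $(1,0)$, $(2,0)$ and $(0,0)$. The same
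acceleration would add a whole line.

Branching raises a second problem. The matrices met along a branch depend
on the values of the subtrees hanging from it. They need not lie in a
finitely generated monoid, and describing them is the very problem we want
to solve. Moreover, simplifying one branch changes the matrices, and
possibly their ranks, on other branches. We therefore argue by induction
on the size of a tree in which a whole algebraic group counts as one node.

\paragraph{The schema of our proof.}
\begin{enumerate}
\item In Section~\ref{sec:test}, we decide whether a given polynomial
vanishes on all values. This tells us when an approximation from below is
complete.
\item In Section~\ref{sec:productive}, we define productive contexts and
their filtered closures. Trees that use them as macro-steps are called
schemes. We prove that schemes only produce limits of actual values.
\item In Section~\ref{sec:alg}, we prove that finitely many schemes
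suffice, and we deduce the algorithm.
\item In Section~\ref{sec:programs}, we add control states and treat
recursive programs.
\end{enumerate}

\section{Preliminaries}

\paragraph{Vectors.}
We write $\N_\omega=\N\cup\{\omega\}$, with $z<\omega$ and
$\omega+z=\omega+\omega=\omega$ for $z\in\Z$. Order, sum and maximum of
vectors are taken componentwise. We put $[j]=\{1,\dots,j\}$, so that
$[0]=\emptyset$. By Dickson's lemma, every infinite sequence in
$\N_\omega^d$ has an infinite nondecreasing subsequence, and every
increasing sequence of upward closed subsets of $\N^d$ is eventually
constant.

\paragraph{Trees and contexts.}
Trees are finite terms over a ranked alphabet. The subtree of $t$ at node
$\nu$ is $t_\nu$. The \emph{size} of a tree is its number of nodes, and its
\emph{height} is the largest number of edges on a branch. A \emph{context}
$c$ is a tree in which exactly one leaf is a hole. Its \emph{spine}
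consists of the strict ancestors of the hole. Filling the hole with a tree
$t$ gives $c[t]$, and filling it with a context $c'$ gives the context
$cc'$.

\paragraph{Zariski closure.}
Let $\K$ be the field of algebraic numbers. The closure $\overline S$ of
$S\subseteq\K^n$ is the set of common zeros of all polynomials vanishing
on $S$. To \emph{compute} a closed set is to compute generators of its
ideal. All the sets we compute are defined over $\Q$. We use the following
standard facts. Polynomial maps are continuous, and
$\overline{S\times T}=\overline S\times\overline T$. Every union of open
sets is equal to a finite subunion. The closure of the image of a given
constructible set under a polynomial map is computable, by elimination.

\paragraph{Stable matrices.}
A square matrix $g$ is \emph{stable} if $g$ and $g^2$ have the same rank.
Its image and kernel are then complementary. We let $e_g$ be the
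projection onto the image of $g$ along its kernel. It is rational if $g$
is.

For a projection $e$ of rank $\rho$, let $G_e$ be the set of matrices over
$\K$ with the same image and kernel as $e$. Equivalently, $G_e$ consists of
the matrices $g=ege$ of rank $\rho$. It is a group with identity $e$, and
inverses are always taken in this group. If $e$ is rational, a rational
basis of its image identifies $G_e$ with $\GL_\rho(\K)$ and preserves
rationality. For $\rho=0$ the group is trivial. We rely on three published
results.

\begin{theorem}\label{thm:groups}
In $\GL_\rho(\K)$, with the Zariski topology:
\begin{enumerate}
\item the closure of a nonempty subsemigroup is a subgroup
\textup{\cite{DJK}};
\item the closure of the subgroup generated by a given finite set of
rational matrices is computable \textup{\cite{DJK}};
\item there is no infinite strictly increasing chain of closures of
subgroups of $\GL_\rho(\Q)$ \textup{\cite[Th.~11]{NPSSW}}.
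\end{enumerate}
\end{theorem}

\section{Multilinear Vector Addition Systems}

\begin{definition}
A \emph{multilinear VAS} $\VV$ with $d$ counters and values in $\Q^n$
consists of an initial vector $\ini\in\N^d$ and a finite ranked alphabet
$\Sigma$. Each symbol $\sigma\in\Sigma$ of arity $k\geq0$ comes with
\begin{itemize}
\item a multilinear map $\mu_\sigma:(\Q^n)^k\to\Q^n$, which is a vector if
$k=0$;
\item a \emph{displacement} $a_\sigma\in\Z^d$;
\item a \emph{level} $j_\sigma\in\{0,\dots,d\}$;
\item a set $J_\sigma\subseteq[d]$ of \emph{shared} counters, the other
ones being \emph{copied}.
\end{itemize}
\end{definition}

Control states are postponed to Section~\ref{sec:programs}. The
\emph{value} of a tree is given by
\[
\val(\sigma(t_1,\dots,t_k))=\mu_\sigma(\val(t_1),\dots,\val(t_k)).
\]
A \emph{run} on a tree from $x\in\N^d$ starts at the root with counters
$x$. A node labeled $\sigma$ adds $a_\sigma$ to the counters it receives,
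and the result must be nonnegative. It then sets the counters in
$[j_\sigma]$ to zero. If it has children, it splits each shared counter
among them in an arbitrary way, and hands each copied counter to all of
them. We let $\Val(\VV)$ be the set of values of the trees that have a run
from $\ini$. Here is our main result.

\begin{theorem}\label{thm:main}
Given a multilinear VAS $\VV$, one can compute $\overline{\Val(\VV)}$.
\end{theorem}

It is convenient to describe runs from the leaves upwards. For
$r_1,\dots,r_k\in\N_\omega^d$, let $s(i)=\sum_l r_l(i)$ if
$i\in J_\sigma$, and $s(i)=\max_l r_l(i)$ otherwise, with $s=0$ when
$k=0$. We define a partial function by
\begin{equation}\label{eq:dem}
\sigma(r_1,\dots,r_k)=\max(0,\,s-a_\sigma),
\qquad\text{defined if and only if $s$ vanishes on $[j_\sigma]$.}
\end{equation}
The \emph{demand} $\dem(t)\in\N^d$ of a tree is obtained by evaluating it
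with these partial functions. An inequality such as $\dem(t)\leq x$ always
includes the assertion that its left side is defined. By an immediate
induction, $t$ has a run from $x$ if and only if $\dem(t)\leq x$.

The functions~\eqref{eq:dem} are \emph{monotone}: if they are defined on
some arguments, then they are defined on smaller arguments, with a smaller
or equal result. They also treat each counter independently of the others.

\section{Polynomials vanishing on all values}\label{sec:test}

This section combines the linearization used in~\cite{MS} with the
backward algorithm for well-structured systems~\cite{ACJT}.

\begin{theorem}\label{thm:test}
Given a multilinear VAS $\VV$ and a rational polynomial $P$, one can
decide whether $P$ vanishes on $\Val(\VV)$.
\end{theorem}

\begin{proof}
We first reduce to linear forms. Extend each $\mu_\sigma$ to
$\Q\oplus\Q^n$ by
\[
\bigl((z_1,v_1),\dots,(z_k,v_k)\bigr)\mapsto
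\bigl(z_1\cdots z_k,\ \mu_\sigma(v_1,\dots,v_k)\bigr),
\]
and take the $D$-th tensor power of this multilinear map, where $D\geq1$
bounds the degree of $P$. In the resulting system, the value of $t$ is
$(1,\val(t))^{\otimes D}$, and $P(\val(t))$ is a linear form in this
vector. Hence it suffices to compute the linear span of the values of a
multilinear VAS.

For $x\in\N^d$, let $W_h(x)$ be the span of the values of the trees of
height at most $h$ and demand at most $x$. By multilinearity and monotony,
$W_{h+1}(x)$ is spanned by the sets
$\mu_\sigma(W_h(r_1),\dots,W_h(r_k))$, for all $\sigma$ and all
$r_1,\dots,r_k\in\N^d$ such that $\sigma(r_1,\dots,r_k)\leq x$. So the
function $W_h$ determines the function $W_{h+1}$. If $W_h=W_{h+1}$, then
all later functions are equal to $W_h$, and $W_h(\ini)$ is the required
span.

This equality is decidable. Indeed, there are finitely many trees of
height at most $h+1$. If $N$ bounds the entries of their demands, it is
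enough to compare the two functions on $\{0,\dots,N\}^d$. Finally, the
equality holds for some $h$. For each $l\leq n$, the sets
$\{x\mid\dim W_h(x)\geq l\}$ are upward closed and increase with $h$, so
they are eventually constant. Since $W_h(x)\subseteq W_{h+1}(x)$, equal
dimensions give equal spaces.
\end{proof}

\section{Productive contexts and filtered closures}\label{sec:productive}

We fix a multilinear VAS $\VV$ until the end of Section~\ref{sec:alg}. By
multilinearity, a context $c$ has a rational matrix $\sem c$ such that
$\val(c[t])=\sem c\val(t)$, and $\sem{cc'}=\sem c\sem{c'}$. It also induces
a monotone partial function $r\mapsto c(r)$ on $\N^d$, with
$\dem(c[t])=c(\dem(t))$.

The \emph{level} of $c$ is the largest level on its spine, and is $0$ if
the spine is empty. If $c(0)$ is defined, the \emph{effect}
$\delta_c\in\Z^d$ is the sum of the contributions of the nodes of the
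spine. On a copied counter $i$, a node labeled $\sigma$ contributes
$a_\sigma(i)$. On a shared counter, it contributes $a_\sigma(i)$ minus the
demands in counter $i$ of its children that do not lead to the hole.

\begin{lemma}\label{lem:context}
Let $c$ be a context of level at most $j$ such that $c(0)$ is defined, and
let $r\in\N^d$ vanish on $[j]$. Then $c(r)$ is defined, it agrees with
$c(0)$ on $[j]$, and
\begin{equation}\label{eq:context}
c(r)(i)=\max\bigl(c(0)(i),\ r(i)-\delta_c(i)\bigr)\qquad\text{for }i>j.
\end{equation}
\end{lemma}

\begin{proof}
Along the spine, definedness only involves the counters in $[j]$, on which
$r$ agrees with $0$. This gives the first two assertions. For a spine with
one node, \eqref{eq:context} is read off~\eqref{eq:dem}. The general case
follows by composition, because
$\max(b,\max(b',z-\delta')-\delta)=\max(\max(b,b'-\delta),\,z-\delta-\delta')$.
\end{proof}

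Let $x\in\N_\omega^d$ vanish on $[j]$. We denote by $\Loop_j(x)$ the set
of contexts $c$ of level at most $j$ such that
\[
c(0)\leq x,\qquad\text{and}\qquad
\delta_c(i)\geq0\ \text{ for all $i>j$ with $x(i)<\omega$.}
\]
Membership in this set is decidable. By Lemma~\ref{lem:context}, it is
closed under composition. Moreover, if $y$ also vanishes on $[j]$, then
\begin{equation}\label{eq:loopmono}
x\leq y\quad\Longrightarrow\quad\Loop_j(x)\subseteq\Loop_j(y).
\end{equation}

\begin{definition}
A context $p\in\Loop_j(x)$ is \emph{productive} if $\sem p$ is stable. The
triple $m=(j,x,p)$ is then called a \emph{macro-step}. We put
\[
I_m=\{i>j\mid x(i)<\omega\text{ and }\delta_p(i)>0\},
\]
we let $\hat x_m$ be obtained from $x$ by writing $\omega$ on $I_m$, and we
let $e_m=e_{\sem p}$. The \emph{filtered closure} $H_m$ of $m$ is the
closure in $G_{e_m}$ of the set
\[
\bigl\{\sem c\ \bigm|\ c\in\Loop_j(\hat x_m)\bigr\}\cap G_{e_m}.
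\]
\end{definition}

The filtered covers of~\cite{BFLZ} retain the vectors with prescribed
components before closing downwards. Here we retain the matrices with a
prescribed image and kernel before taking the Zariski closure.

\begin{lemma}\label{lem:group}
The set $H_m$ is a subgroup of $G_{e_m}$. If $c\in\Loop_j(\hat x_m)$ and
$e_m\sem c\,e_m\in G_{e_m}$, then $e_m\sem c\,e_m\in H_m$.
\end{lemma}

\begin{proof}
The set defining $H_m$ is a semigroup, and it contains $\sem p$
by~\eqref{eq:loopmono}. So $H_m$ is a group by
Theorem~\ref{thm:groups}(1). Put $g=e_m\sem c\,e_m$. The matrix
$\sem{pcp}=\sem p\,g\,\sem p$ lies in $G_{e_m}$, hence in $H_m$. Therefore
$g=\sem p^{-1}\sem{pcp}\sem p^{-1}$ lies in $H_m$.
\end{proof}

We now use a macro-step $m=(j,x,p)$ as a unary symbol of level $j$. Its
demand function is defined on the vectors $r\in\N_\omega^d$ vanishing on
$[j]$, by
\begin{equation}\label{eq:macro}
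m(r)(i)=\begin{cases}
x(i)&\text{if }i\in I_m,\\
\max(x(i),r(i))&\text{otherwise.}
\end{cases}
\end{equation}
Thus $m$ requires $x$, and it satisfies any demand on the counters of
$I_m$.

\begin{definition}
A \emph{scheme} is a tree over $\Sigma$ and the macro-steps. Its demand,
in $\N_\omega^d$, is given by~\eqref{eq:dem} and~\eqref{eq:macro}. A scheme
$u$ is \emph{valid} if $\dem(u)\leq\ini$. Its set of values
$\Val(u)\subseteq\K^n$ is defined by
\[
\Val(\sigma(u_1,\dots,u_k))=\mu_\sigma(\Val(u_1),\dots,\Val(u_k)),
\qquad
\Val(m(u))=H_m\cdot\Val(u).
\]
\end{definition}

An \emph{instance} of a scheme $u$ with defined demand is a tree $t$ over
$\Sigma$ obtained as follows. Each occurrence of a macro-step $m=(j,x,p)$
is replaced by some context $c\in\Loop_j(\hat x_m)$ with
$\sem c\in G_{e_m}$, in such a way that
\begin{equation}\label{eq:instance}
\dem(t_\nu)\leq\dem(u_\nu)\qquad\text{for every node $\nu$ of $u$.}
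\end{equation}
Here $t_\nu$ is the subtree of $t$ that replaces $u_\nu$. Note that the
value of an instance of a valid scheme belongs to $\Val(\VV)$.

\begin{proposition}\label{prop:sound}
If $\dem(u)$ is defined, then $\Val(u)$ is contained in the closure of the
set of values of the instances of $u$. In particular,
$\Val(u)\subseteq\overline{\Val(\VV)}$ if $u$ is valid.
\end{proposition}

\begin{proof}
Call this closure $Z(u)$. We argue by induction on $u$. Let first
$u=\sigma(u_1,\dots,u_k)$. By monotony, applying $\sigma$ to any instances
of $u_1,\dots,u_k$ yields an instance of $u$. By continuity, $Z(u)$
contains $\mu_\sigma(Z(u_1),\dots,Z(u_k))$, which contains $\Val(u)$.

Let now $u=m(u')$ with $m=(j,x,p)$. Fix an instance $t$ of $u'$, and a
context $c\in\Loop_j(\hat x_m)$ with $\sem c\in G_{e_m}$. We claim that
$p^lc[t]$ is an instance of $u$ for all large enough $l$. The context
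$p^lc$ belongs to $\Loop_j(\hat x_m)$, and its matrix belongs to
$G_{e_m}$. The vector $r=\dem(t)\leq\dem(u')$ vanishes on $[j]$. By
Lemma~\ref{lem:context}, the demand of $p^lc[t]$ is defined and vanishes on
$[j]$. It remains to check~\eqref{eq:instance} at the root for $i>j$.
\begin{itemize}
\item If $x(i)=\omega$, then $\dem(u)(i)=\omega$.
\item If $x(i)<\omega$ and $i\notin I_m$, then $\hat x_m(i)=x(i)$. So
\eqref{eq:context} bounds $(p^lc)(r)(i)$ by $\max(x(i),r(i))$, which is at
most $\dem(u)(i)$.
\item If $i\in I_m$, we apply~\eqref{eq:context} to $p^l\in\Loop_j(x)$ and
to the vector $c(r)$. This gives the bound
$\max(x(i),\,c(r)(i)-l\delta_p(i))$, which is $x(i)$ for large $l$.
\end{itemize}
This proves the claim, say for $l\geq l_0\geq1$.

By Theorem~\ref{thm:groups}(1), the closure of
$\{\sem p^l\mid l\geq l_0\}$ contains $e_m$. Hence $Z(u)$ contains
$e_m\sem c\val(t)=\sem c\val(t)$. Letting $c$ vary, we get
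$H_m\cdot\val(t)\subseteq Z(u)$. Letting $t$ vary, we get
$H_m\cdot Z(u')\subseteq Z(u)$, and the induction hypothesis concludes.
\end{proof}

\section{Computing the closure of a multilinear VAS}\label{sec:alg}

The following converse of Proposition~\ref{prop:sound} is the core of the
paper.

\begin{proposition}\label{prop:complete}
There is a finite set $U$ of valid schemes such that
$\overline{\Val(\VV)}=\bigcup_{u\in U}\overline{\Val(u)}$.
\end{proposition}

We shall replace part of any long branch by a single macro-step. This
requires two lemmas on counters and two lemmas on matrices.

\paragraph{Counters along a branch.}
We assign a \emph{supply} in $\N_\omega^d$ to each node of a valid scheme.
The root has supply $\ini$. Let $\nu$ be a node of level $j$ and supply
$x$, and let $\nu'$ be a child of $\nu$. The supply $x'$ of $\nu'$
vanishes on $[j]$. For $i>j$, we put $x'(i)=\omega$ if $x(i)=\omega$, or if
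$\nu$ is a macro-step $m$ with $i\in I_m$. In the remaining cases
$x'(i)=x(i)+\gamma$, where the \emph{increment} $\gamma$ is
\begin{itemize}
\item $0$, if $\nu$ is a macro-step;
\item $a_\sigma(i)$, if $\nu$ is labeled $\sigma$ and $i$ is copied;
\item $a_\sigma(i)$ minus the demands in counter $i$ of the siblings of
$\nu'$, if $\nu$ is labeled $\sigma$ and $i$ is shared.
\end{itemize}

\begin{lemma}\label{lem:supply}
Let $\nu$ be a node of a valid scheme $u$. Its supply $x$ is well defined,
and $\dem(u_\nu)\leq x$. Replacing $u_\nu$ by any scheme of demand at most
$x$ yields a valid scheme.
\end{lemma}

\begin{proof}
This is clear at the root. Assume it for $\nu$, of level $j$, and let
$\nu'$ be a child of $\nu$. View the demand at $\nu$ as a function of the
demand $r$ at $\nu'$. It suffices to show that it is defined and at most
$x$ if and only if $r\leq x'$. We do this counter by counter, using that it
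holds for the current value of $r$.

For $i\leq j$, definedness means $r(i)=0$, which is the current value. For
$i>j$ with $x(i)=\omega$, there is no constraint. If $\nu$ is a macro-step
$m$ and $i\in I_m$, the demand at $\nu$ does not depend on $r(i)$, so there
is no constraint either. In the remaining cases $x(i)$ is finite, hence so
are the demands of the siblings in counter $i$. The demand at $\nu$ then
has the form $\max(b,r(i)-\gamma)$, where $b$ does not depend on $r$. The
current value shows that $b\leq x(i)$. So the constraint is
$r(i)\leq x(i)+\gamma$.
\end{proof}

\begin{lemma}\label{lem:branch}
For every $M\geq1$ there is $B$ with the following property. In every
valid scheme of height greater than $B$, there are nodes
$\nu_0,\dots,\nu_M$ of depth at most $B$, each a strict ancestor of the
next one, and a number $j$, such that:
\begin{enumerate}
\item all nodes on the path from $\nu_0$ to $\nu_M$, except possibly
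$\nu_M$, have level at most $j$;
\item the supplies $x_0,\dots,x_M$ of $\nu_0,\dots,\nu_M$ vanish on $[j]$,
have the same $\omega$-components, and satisfy $x_0\leq\dots\leq x_M$.
\end{enumerate}
Moreover, the supplies of the nodes of depth at most $B$ in valid schemes
form a finite set $\Xi$.
\end{lemma}

\begin{proof}
Let $A$ bound the absolute values of the entries of $\ini$ and of the
displacements. At depth $l$, the finite entries of a supply are at most
$(l+1)A$. This gives the last assertion. It also shows that the sequences
of pairs (supply, level), read along paths from the root in valid schemes,
form a finitely branching tree under the prefix order.

If no suitable $B$ exists, K\"onig's lemma gives an infinite sequence in
this tree, no prefix of which contains the required pattern. Let $j$ be the
largest level that occurs in it infinitely often. From some position on,
all levels are at most $j$. Infinitely many later positions directly
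follow a node of level $j$, and their supplies vanish on $[j]$. Infinitely
many of these supplies have the same $\omega$-components, and by Dickson's
lemma $M+1$ of them form a nondecreasing sequence. This is a
contradiction.
\end{proof}

\paragraph{Matrices along a branch.}
Lemmas of the following kind are classical for matrix
semigroups~\cite{Reu,Okn}, and similar uses of exterior powers appear
in~\cite{HOPW,ANSW}.

\begin{lemma}\label{lem:ramsey}
There is $M$, depending only on $n$, with the following property. Let
$s_1,\dots,s_M$ be $n\times n$ matrices, and put
$s_{a,b}=s_{a+1}\cdots s_b$. Then there are
$0\leq a_0<a_1<a_2<a_3\leq M$ with $a_2\geq a_1+2$ such that the six
matrices $s_{a_k,a_l}$, for $k<l$, are stable and have the same rank.
\end{lemma}

\begin{proof}
Color a pair $a<b$ by the rank of $s_{a,b}$ and by whether this matrix is
stable. For $M$ large enough, Ramsey's theorem gives a monochromatic set
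$T$ of size $2^n+5$, say with rank $\rho$. If its color is ``stable'', we
take five elements of $T$ and drop the third one.

Suppose that its color is ``not stable'', so that $\rho\geq1$. For $a<b$ in
$T$, the exterior power $\Lambda^\rho s_{a,b}$ has rank one and square
zero. Let $T'$ be $T$ without its two extreme elements, and let $a^-$ and
$a^+$ be the neighbors in $T$ of $a\in T'$. Choose a column $v_a$ spanning
the image of $\Lambda^\rho s_{a,a^+}$, and a row $w_a$ spanning the row
space of $\Lambda^\rho s_{a^-,a}$. Since
$\Lambda^\rho s_{a^-,a^+}\neq0$, we have $w_av_a\neq0$. For $a<b$ in $T'$,
the matrix $\Lambda^\rho s_{a,b}$ is a nonzero multiple of $v_aw_b$, so
$w_bv_a=0$. Thus the matrix $(w_bv_a)_{a,b\in T'}$ is triangular and
invertible. The $2^n+3$ vectors $v_a$ are then independent in a space of
dimension $\binom n\rho\leq2^n$, which is impossible.
\end{proof}

The next lemma moves a factor into a prescribed group $G_e$, provided that
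it is flanked by two factors of the same rank as the whole product.

\begin{lemma}\label{lem:exchange}
Let $e$ be a projection of rank $\rho$, and let $f,g,f'$ be matrices.
Assume that $f$, $f'$, $fgf'$, $ef$, $fe$, $ef'$ and $f'e$ all have rank
$\rho$. Then $efe$, $ef'e$ and $efgf'e$ belong to $G_e$, and
\begin{equation}\label{eq:h}
h=(efe)^{-1}\,(efgf'e)\,(ef'e)^{-1}
\qquad\text{satisfies}\qquad fhf'=fgf'.
\end{equation}
\end{lemma}

\begin{proof}
The hypotheses say that $e$ is injective on $\im f$ and on $\im f'$, that
$\im fe=\im f$, and that $\im f'e=\im f'$. Hence $efe$ and $ef'e$ have rank
$\rho$. So has $efgf'e$, because $\im fgf'e=\im fgf'=\im f$.

The matrices $f(efe)^{-1}f$ and $f$ have their images in $\im f$, and
multiplying either of them on the left by $e$ gives $ef$. Therefore
$f(efe)^{-1}f=f$, and likewise $f'(ef'e)^{-1}f'=f'$. Since elements of
$G_e$ absorb $e$, we obtain
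$fhf'=\bigl(f(efe)^{-1}f\bigr)\,g\,\bigl(f'(ef'e)^{-1}f'\bigr)=fgf'$.
\end{proof}

\paragraph{Choosing finitely many macro-steps.}
Take $M$ from Lemma~\ref{lem:ramsey}, and then $B$ and $\Xi$ from
Lemma~\ref{lem:branch}. Let $j\leq d$ and $\rho\leq n$, and let $x\leq y$ be
vectors of $\Xi$ vanishing on $[j]$. We denote by $\MM(j,x,y,\rho)$ the
set of macro-steps $m=(j,x,p)$ such that $y\leq\hat x_m$ and $e_m$ has rank
$\rho$. For such a macro-step, let
\[
O_m=\bigl\{(f,f')\ \bigm|\ e_mf,\ fe_m,\ e_mf',\ f'e_m
\text{ have rank }\rho\bigr\}.
\]
These four ranks are always at most $\rho$, so $O_m$ is open. The union of
the sets $O_m$, for $m\in\MM(j,x,y,\rho)$, is therefore already the union
of finitely many of them. We fix such a finite choice for each of the
finitely many tuples $(j,x,y,\rho)$, and we call $\MM$ the finite set of
all chosen macro-steps.

\begin{lemma}\label{lem:shrink}
Let $u$ be a valid scheme over $\Sigma\cup\MM$ of height greater than $B$,
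and let $t$ be an instance of $u$. There is a valid scheme $u'$ over
$\Sigma\cup\MM$, of smaller size than $u$, such that
$\val(t)\in\Val(u')$.
\end{lemma}

\begin{proof}
Take $j$, $\nu_0,\dots,\nu_M$ and $x_0,\dots,x_M$ from
Lemma~\ref{lem:branch}. For $a<b$, let $c_{a,b}$ be the context of $t$
between $\nu_a$ and $\nu_b$, so that $t_{\nu_a}=c_{a,b}[t_{\nu_b}]$. We
first show that
\begin{equation}\label{eq:segment}
c_{a,b}\in\Loop_j(x_a),\qquad\text{and}\qquad
x_b(i)\leq x_a(i)+\delta_{c_{a,b}}(i)
\ \text{ if $i>j$ and $x_a(i)<\omega$.}
\end{equation}
The context $c_{a,b}$ has level at most $j$, because a macro-step is
replaced by a context of at most its own level. By monotony,
\eqref{eq:instance} and Lemma~\ref{lem:supply}, we have
$c_{a,b}(0)\leq\dem(t_{\nu_a})\leq\dem(u_{\nu_a})\leq x_a$.

Let now $i>j$ with $x_a(i)<\omega$. Counter $i$ is not reset between
$\nu_a$ and $\nu_b$, and $x_b(i)<\omega$, so its supply is finite all along
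this path. We compare, node by node, the increment of the supply with the
contribution to $\delta_{c_{a,b}}(i)$. For a node labeled in $\Sigma$, the
contribution is at least the increment, by~\eqref{eq:instance} applied to
its other children. Consider a macro-step $m'=(j',x',p')$ on the path. We
have $i\notin I_{m'}$, since the next supply is finite. We also have
$x'(i)<\omega$, by~\eqref{eq:macro} and Lemma~\ref{lem:supply}. Thus
$\hat x_{m'}(i)<\omega$, and the context replacing $m'$ has a nonnegative
effect on $i$, while the increment is $0$. Summing along the path gives the
inequality in~\eqref{eq:segment}. As $x_a\leq x_b$, it implies
$\delta_{c_{a,b}}(i)\geq0$, and~\eqref{eq:segment} is proved.

Apply Lemma~\ref{lem:ramsey} to the matrices $s_a=\sem{c_{a-1,a}}$. It
gives indices $a_0<a_1<a_2<a_3$ and a rank $\rho$. Put
\[
f=\sem{c_{a_0,a_1}},\quad g=\sem{c_{a_1,a_2}},\quad
f'=\sem{c_{a_2,a_3}},\quad x=x_{a_1},\quad y=x_{a_2}.
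\]
By~\eqref{eq:segment}, the triple $m_0=(j,x,c_{a_1,a_2})$ belongs to
$\MM(j,x,y,\rho)$. The matrices $fg$ and $gf'$ are stable of rank $\rho$.
Looking at their squares, we see that $gf$ and $f'g$ have rank $\rho$ too.
Since $e_{m_0}$ has the same image and kernel as $g$, this means that
$(f,f')\in O_{m_0}$. By the choice of $\MM$, there is
$m\in\MM\cap\MM(j,x,y,\rho)$ such that $(f,f')\in O_m$.

We have $x_{a_0}\leq x\leq y\leq\hat x_m$. By~\eqref{eq:loopmono}
and~\eqref{eq:segment}, the matrices $f$, $f'$ and $fgf'$ come from
contexts of $\Loop_j(\hat x_m)$. Apply Lemma~\ref{lem:exchange} with
$e=e_m$. By Lemma~\ref{lem:group}, the three factors of $h$
in~\eqref{eq:h} belong to $H_m$. So there is $h\in H_m$ such that
$fhf'=fgf'$.

Let $u'$ be obtained from $u$ by replacing the subtree at $\nu_{a_1}$ with
$m(u_{\nu_{a_2}})$. This removes at least two nodes and adds one. By
Lemma~\ref{lem:supply}, $\dem(u_{\nu_{a_2}})\leq y\leq\hat x_m$. So the new
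subtree has demand $x$ by~\eqref{eq:macro}, and $u'$ is valid by the same
lemma. Finally, evaluate $u'$ by using $h$ at the new node, and at every
other macro-step the matrix of the context that replaces it in $t$. If $C$
is the matrix of the context of $t$ above $\nu_{a_0}$, the result is
\[
C\,fhf'\,\val(t_{\nu_{a_3}})=C\,fgf'\,\val(t_{\nu_{a_3}})=\val(t).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Let $U$ be the finite set of valid schemes over $\Sigma\cup\MM$ of height
at most $B$, and let $Y=\bigcup_{u\in U}\overline{\Val(u)}$. This set is
closed, and $Y\subseteq\overline{\Val(\VV)}$ by
Proposition~\ref{prop:sound}.

We show that $\Val(u)\subseteq Y$ for every valid scheme $u$ over
$\Sigma\cup\MM$, by induction on its size. This is clear if its height is
at most $B$. Otherwise, by Lemma~\ref{lem:shrink} and the induction
hypothesis, the value of every instance of $u$ lies in $Y$. Since $Y$ is
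closed, Proposition~\ref{prop:sound} gives $\Val(u)\subseteq Y$. A tree
over $\Sigma$ with a run from $\ini$ is a valid scheme, so
$\Val(\VV)\subseteq Y$.
\end{proof}

Observe that the induction returns to actual trees at every step. This is
why we never have to consider ranks that occur only at limit points.

\paragraph{The algorithm.}
Neither $\MM$ nor the groups $H_m$ were constructed effectively, so we
approximate them from below. For a macro-step $m=(j,x,p)$, let $H_m^s$ be
the closure in $G_{e_m}$ of the group generated by the matrices
$\sem c\in G_{e_m}$, where $c\in\Loop_j(\hat x_m)$ has size at most $s$.
For $s=1,2,\dots$, the algorithm does the following.
\begin{enumerate}
\item List the macro-steps $m=(j,x,p)$ such that the size of $p$ and the
finite entries of $x$ are at most $s$. Compute $H_m^s$ for each of them.
\item List the valid schemes of height at most $s$ over $\Sigma$ and these
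macro-steps. Compute the closure $Y_s$ of the union of their sets of
values, using $H_m^s$ in place of $H_m$.
\item If all generators of the ideal of $Y_s$ vanish on $\Val(\VV)$, return
$Y_s$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Step~1 is effective by Theorem~\ref{thm:groups}(2). Step~2 is effective
because the set of values of a scheme is the image of a product of groups
under an explicit polynomial map. Step~3 is effective by
Theorem~\ref{thm:test}.

Since $H_m^s\subseteq H_m$, Proposition~\ref{prop:sound} gives
$Y_s\subseteq\overline{\Val(\VV)}$. Step~3 tests the converse inclusion, so
any returned set is correct. For a fixed $m$, the chain $(H_m^s)_s$ is
eventually constant by Theorem~\ref{thm:groups}(3). Its last member is
closed in $G_{e_m}$ and contains the set defining $H_m$, so it equals
$H_m$. For $s$ large enough, all schemes of the set $U$ of
Proposition~\ref{prop:complete} are therefore listed, with their full
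groups. Then $Y_s=\overline{\Val(\VV)}$, and the algorithm stops.
\end{proof}

\section{Polynomial invariants are computable for recursive programs}
\label{sec:programs}

We first add control states. In a \emph{multilinear VASS}, each state $q$
of a finite set has its own space $V_q=\Q^{n_q}$. Each symbol has a type
$(q;q_1,\dots,q_k)$ and a map $V_{q_1}\times\dots\times V_{q_k}\to V_q$,
which is now allowed to be \emph{affine} in each argument. Counters behave
as before. We let $\Val_q$ be the set of values of the well-typed trees of
type $q$ that have a run from $\ini$.

\begin{lemma}\label{lem:states}
Given a multilinear VASS and a state $q$, one can compute
$\overline{\Val_q}$.
\end{lemma}

\begin{proof}
A map that is affine in each of its $k$ arguments can be written
$\sum_{S\subseteq[k]}F_S$, where $F_S$ is multilinear in the arguments
indexed by $S$ and ignores the other ones. We turn it into the multilinear
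map
\[
\bigl((z_1,v_1),\dots,(z_k,v_k)\bigr)\mapsto
\Bigl(z_1\cdots z_k,\ \sum_{S}\Bigl(\prod_{l\notin S}z_l\Bigr)
F_S\bigl((v_l)_{l\in S}\bigr)\Bigr).
\]
We extend it to the direct sum of all spaces $\Q\oplus V_{q'}$, by
projecting each argument on the summand prescribed by the type of the
symbol. This defines a multilinear VAS $\VV$. In $\VV$, an ill-typed tree
has value $0$, and a well-typed tree of type $q'$ and value $v$ has value
$(1,v)$ in the summand of $q'$. Hence $\Val(\VV)$ is the union of
$\{1\}\times\Val_q$ and of a set on which the extra coordinate of the
summand of $q$ is $0$. Intersecting $\overline{\Val(\VV)}$ with the
hyperplane where this coordinate is $1$ gives
$\{1\}\times\overline{\Val_q}$.
\end{proof}

\begin{definition}
A \emph{recursive affine program with counters} is a finite set of
procedures. Each of them is a finite graph of locations, with an entry and
an exit. Each activation of a procedure owns a vector $z\in\Q^k$ of
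variables and a vector of counters in $\N^d$. There are two kinds of
edges.
\begin{itemize}
\item An \emph{assignment} $(A,a,j)$ replaces $z$ by $Az$, adds $a\in\Z^d$
to the counters, and resets those in $[j]$. It blocks if the addition makes
a counter negative.
\item A \emph{call} $(P,B,C,D)$ starts procedure $P$ with variables $Bz$
and a copy of the counters. If $P$ exits with variables $z'$, the caller
resumes with variables $Cz+Dz'$ and with its own counters.
\end{itemize}
Here $A,B,C,D$ are rational matrices. Execution starts at the entry of a
main procedure, with given variables $z_0$ and counters $\ini$.
\end{definition}

Constants are handled by keeping one coordinate of $z$ equal to $1$. The
matrix $B$ passes global variables and parameters, $C$ restores the local
variables of the caller, and $D$ retrieves global variables and return
values. For $d=0$, we get the usual recursive affine programs with local
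variables.

\begin{theorem}\label{thm:programs}Given a recursive affine program with counters and a location
$\ell_{\mathit f}$, one can compute the ideal of all polynomials in the
variables that vanish whenever $\ell_{\mathit f}$ is reached.
\end{theorem}

\begin{proof}
We build a multilinear VASS with two states $T_\ell$ and $R_\ell$ per
location $\ell$. Values are $k\times k$ matrices, and all counters are
copied. Trees of type $T_\ell$ describe executions from $\ell$ to the exit
of the same activation. Trees of type $R_\ell$ describe executions from
$\ell$ to $\ell_{\mathit f}$, possibly with pending calls. In both cases,
the value maps the initial variables to the final ones. The symbols are as
follows, where $S$ stands for $T$ or $R$.
\begin{itemize}
\item A constant of type $T_\ell$ for each exit $\ell$, and one of type
$R_{\ell_{\mathit f}}$. Their value is the identity.
\item For an assignment $(A,a,j)$ from $\ell$ to $\ell'$, a symbol of type
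$(S_\ell;S_{\ell'})$ with map $X\mapsto XA$, displacement $a$ and level
$j$.
\item For a call $(P,B,C,D)$ from $\ell$ to $\ell'$, where $P$ has entry
$\ell_P$, a symbol of type $(S_\ell;T_{\ell_P},S_{\ell'})$ with map
$(X,X')\mapsto X'(C+DXB)$, and a symbol of type $(R_\ell;R_{\ell_P})$ with
map $X\mapsto XB$.
\end{itemize}
Unspecified displacements and levels are zero. All maps are affine in each
argument. By induction on executions, the vectors reachable at
$\ell_{\mathit f}$ are exactly the $Xz_0$ with $X\in\Val_{R_{\ell_0}}$,
where $\ell_0$ is the entry of the main procedure. We compute
$\overline{\Val_{R_{\ell_0}}}$ by Lemma~\ref{lem:states}, and then the
closure of its image under $X\mapsto Xz_0$.
\end{proof}

We record some further instances of Lemma~\ref{lem:states}.

\begin{corollary}
The Zariski closure of each of the following sets is computable.
\begin{enumerate}
\item The least subset of $\Q^n$ that contains finitely many given vectors
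and is closed under finitely many given bilinear products.
\item The set $\varphi(L)$, where $\varphi$ is a morphism to rational
matrices, and $L$ is a context-free language or the coverability language
of a VASS of any dimension with resets of the sets $[j]$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $d=0$, one constant per vector and one binary symbol per
product. For a grammar, take one state per nonterminal and one symbol per
production, whose map is the product read on its right-hand side. For a
VASS, take one unary symbol per transition, with map
$X\mapsto\varphi(w)X$ if the transition reads $w$. Add a constant at the
accepting state, whose value is the identity and whose displacement is the
opposite of the vector to be covered.
\end{proof}

\section{Conclusion and perspectives}

\paragraph{Summary.}
We have shown that the Zariski closure of the values of a multilinear VAS
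is described by finitely many schemes, whose macro-steps are filtered
closures of productive contexts. Combined with a vanishing test, this
yields an algorithm for computing the closure. All polynomial invariants of
recursive affine programs with local variables and counters can thus be
computed.

\paragraph{On the two restrictions.}
Neither multilinearity nor the nesting of resets can simply be dropped.
With arbitrary polynomial maps, the closure is not computable, already for
programs without procedures or counters~\cite{HOPW}. With arbitrary resets,
rational variables can mirror the counters of a reset VASS, and the closure
of their reachable values is finite if and only if the VASS is bounded.
This property is undecidable~\cite{DFS}. The same problem is the starting
point of the reduction to indexed languages in~\cite{ANSW}.

\paragraph{Complexity.}
We obtain no bound on the running time. The proof does not bound the size
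of the contexts occurring in $\MM$, nor the stage at which $H_m^s$ reaches
$H_m$. On the other hand, the algorithm never calls a reachability
procedure for Vector Addition Systems.

\paragraph{Future work.}
We have not treated acceptance with exact counter values, nor counters that
are returned to the caller. Both features break the monotony on which
Lemma~\ref{lem:supply} and Theorem~\ref{thm:test} depend. Reachability has
recently been proved decidable for branching VAS~\cite{BLS} and for
pushdown VASS~\cite{GKM}. It is natural to ask whether the closure remains
computable for these two models under arbitrary multilinear updates.

\end{document}
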